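# Shortest common superstring can be approximated within a factor below 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that finds a common superstring of length at most $(2-10^{-6})\,\mathrm{OPT}$ for every finite set of strings. The best previous factor was 2. When the strings have only short self-overlaps, our factor approaches 1.848.

## 1. Introduction

In the *shortest common superstring* problem (SCS), we are given a finite set $S$ of strings and seek a shortest string containing each of them as a factor (a contiguous substring). Let OPT be its length. SCS is the classical optimization model of genome assembly. Cairo, Rizzi, Tomescu and Zirondelli [1] showed how to find in linear time what all assemblies of a graph have in common, and noted the lack of major theoretical advances on genome assembly. This paper concerns the optimization side of the subject.

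**Previous results.** Tarhio and Ukkonen [2] conjectured in 1988 that the greedy algorithm achieves factor 2, and this factor has been the target since. Blum et al. [3] proved that SCS is MAX SNP-hard and gave a 3-approximation. Later factors include:

| Factor | Authors |
|---|---|
| $5/2$ | Sweedyk [4] |
| $2\frac{11}{23}$ | Mucha [5] |
| $2.466$ | Englert, Matsakis and Veselý [6] |
| $7/3$ | Chukhin, Kulikov, Mihajlin and Smal [7] |
| $2$ | OpenAI [8], September 2026 |

The greedy conjecture itself is false [9]. We show that 2 is not the approximation threshold of SCS.

**Theorem 1.** *There is a deterministic polynomial-time algorithm that, for every finite set of strings over any alphabet, outputs a common superstring of length at most $(2-10^{-6})\,\mathrm{OPT}$.*

A *border* of a string is a proper prefix that is also a suffix.

**Theorem 2.** *If no input $s$ has a border longer than $\beta|s|$, where $0\le\beta<1$, the same algorithm achieves the factor $1.848+0.357\,\beta/(1-\beta)$.*

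The improvement in Theorem 1 is small, and the running time is a polynomial of very large degree. The algorithm is not practical.

**Idea.** The algorithm of [8] covers the inputs by periodic closed walks, called *layers*, of total length at most OPT. A layer of period $p$ costs $p$ to traverse and another $p$ to connect to the rest.

We cut an optimal superstring into *fragments* drawn from a polynomial-size list. If one fragment contains all inputs of a layer, buying it saves $2p$. Otherwise at least two fragments meet the layer, and buying either saves $p$. In both cases the savings add up to twice the period. A linear program finds a fractional family of fragments with this property, and we buy a random part of it.

The difficulty is that layers are connected through one another, so a saving on one layer can disconnect others. The repairs can cancel the gain exactly, to first order in the sampling rate. We analyse three repair policies and show that whenever two of them fail at first order, the third gains at second order.

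**Credit.** Forced counts, layers, links, requests, and the use of maximal rotations to break cycles come from [8]. Sections 3–5 prove a variant of that construction which tolerates removing layers and connecting them externally. The hierarchical graph is from [10]. Lemma 7(a) uses the Rauzy-graph argument of Brlek and Li [11], which was applied to superstrings in [7]. Sampling from a linear program to improve a baseline solution is familiar from [12, 13]. The fragment program and its analysis (Sections 6–8) are the main new ingredients. No result of [7] or [8] is assumed.

## 2. Preliminaries

We may assume that $S$ is nonempty, its strings are nonempty, and none is a factor of another. Let $N$ be their total length. For the analysis, fix an optimal superstring $T$.

Intervals are integer intervals $[l,r)$ with $l\le r$. For $I=[l,r)$ and $I'=[l',r')$, write

- $I\subseteq I'$ if $l'\le l$ and $r\le r'$;
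- $I\preceq I'$ if $l\le l'$ and $r\le r'$;
- $I^+=[l-1,r+1)$ and $I+d=[l+d,r+d)$.

**Walks.** The *hierarchical graph* has all words as vertices. Appending a letter is an arc of cost 1, and deleting the first letter is an arc of cost 0. If $I\preceq I'$ are intervals of a word $U$, there is a walk from $U[I]$ to $U[I']$ of cost $r'-r$. The *excursion* to a word $s$ spells $s$ from the empty word $\varepsilon$ and then deletes it. It costs $|s|$.

Given a collection of closed walks, call a vertex or walk *rooted* if it lies in the component of $\varepsilon$ in their union. If every input is rooted, take an Euler tour of that component from $\varepsilon$. The current vertex is always a suffix of the letters appended so far. Hence the appended letters form a common superstring whose length is at most the total cost.

**Texts.** Order the alphabet. A *text* is a periodic word $A$ indexed by $\mathbb Z$ such that $A[0,\infty)$ is lexicographically largest among the words $A[i,\infty)$. Its least period is $p_A$. Every two-sided periodic word is a shift of exactly one text. Texts are ordered by $A[0,\infty)$.

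**(P1)** Two different words indexed by $\mathbb Z$, with periods $p$ and $q$, agree on fewer than $p+q$ consecutive positions (Fine and Wilf [14]). If $p=q$, they clearly agree on fewer than $p$.

**(P2)** If $A>B$ are texts and $A[0,r)$ is a factor of $B$, then $r<p_B$.

To prove (P2), put $q=p_B$ and let $U$ be a shift of $B$ agreeing with $A$ on $[0,r)$. Since $U[0,\infty)<A[0,\infty)$, their first mismatch $j\ge r$ has $A[j]>U[j]$. Suppose $j\ge q$. Then $A[q,j)=A[0,j-q)$ and $A[j]>U[j]=A[j-q]$. This gives $A[q,\infty)>A[0,\infty)$, a contradiction.

## 3. Layers

A *layer* $C$ on a text $A$ has period $p_C=p=p_A$. It is given by a nondecreasing function $f=f_C:\mathbb Z\to\mathbb Z$ with
$$f(l)>l,\qquad f(l+p)=f(l)+p .$$
An interval $[l,r)$ is *covered* if $r\le f(l)$. Subintervals of covered intervals are covered. A *window* is a covered interval $I=[l,r)$ with $I^+$ uncovered; equivalently, $f(l-1)\le r\le f(l)$.

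The windows form a chain under $\preceq$. One period of this chain spells a closed walk of cost $p$, which we identify with $C$. The *height* $h(C)$ is the least length of a window. Every interval of length at most $h(C)+1$ is covered. Call $C$ *high* if $h(C)>p_C$, and *low* otherwise.

**Lemma 1.** *Let $I_0\subseteq\dots\subseteq I_n$ grow by one position at a time. If $I_0$ is covered and $I_n^+$ is not, then some $I_j$ is a window.*

*Proof.* Take the first $j$ with $I_j^+$ uncovered. Then $I_j$ is covered, since $j=0$ or $I_j\subseteq I_{j-1}^+$. ∎

The *count* of a nonempty word in a family of layers is its number of covered occurrences, taken modulo the period in each layer. A family is *nested* if the functions of layers on the same text are pointwise ordered. Each of its texts then has a *top* layer.

**Lemma 2.** *Let $m$ be a finitely supported nonnegative integer function on nonempty words such that, summing over letters $c$,*
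$$m(s)\ge\sum_c m(cs),\qquad m(s)\ge\sum_c m(sc).\tag{1}$$
*Then one can construct a nested family with counts $m$ and total period $\sum_c m(c)$.*

*Proof.* For each nonempty $s$, take $m(s)-\sum_c m(cs)$ copies of the append arc entering $s$, and $m(s)-\sum_c m(sc)$ copies of the delete arc leaving $s$. The indegree and outdegree of $s$ both equal $m(s)-\sum_{c,d}m(csd)$. Hence $\varepsilon$ is balanced too. Decompose the arcs into closed walks.

Repeat a closed walk of cost $P$ in both directions. It moves an interval along the $P$-periodic word of appended letters, which we shift to be a text. Let $f(l)$ be the right end of the interval when position $l$ is deleted. Then $f$ has the properties of a layer function, with $P$ in place of $p$.

Let $m'$ count covered occurrences over all these walks, modulo their costs. Then $m'(s)-\sum_c m'(cs)$ counts the occurrences $[l,r)$ of $s$ with $f(l-1)<r\le f(l)$. These are the traversals of the append arc entering $s$. Downward induction on length gives $m'=m$.

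Now fix a text, of least period $p$. Replace each function $f$ on it by the $P/p$ functions $l\mapsto f(l+ip)-ip$, for $0\le i<P/p$. The multiset of all resulting values at $l+p$ is the multiset at $l$, increased by $p$. Sorting the values at each $l$ therefore gives nested layers with the same counts. Every letter is covered, so the total period is $\sum_c m(c)$. ∎

A *contact* for a text $A$ consists of a layer $D$ of the family, a shift of its coordinates, and a window $[l,r)$ of the shifted layer with $l\le0<r$. We require that the shifted word of $D$ agree with $A$ on $[l,r)$ but not on all of $\mathbb Z$.

**Proposition 3.** *In polynomial time one can construct a nested family of total period $W\le\mathrm{OPT}$ in which every input is covered and every covered word is a factor of an input. Moreover, for each high layer $C$ on a text $A$, with $g=f_C(0)-p_A$, one of the following holds:*

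1. *some layer $C'$ on $A$ has $g\le f_{C'}(0)<f_C(0)$;*
2. *$A$ has a contact $[l,r)$ with $r\ge g$.*

*Proof.* Pad $T$ with a new letter at each end, and let $\mathrm{occ}$ count occurrences in the padded word. We maintain a function $m\le\mathrm{occ}$ supported on factors of inputs. Initially it is the indicator of $S$.

In each round, raise the values of $m$ minimally, from long words to short words, until (1) holds. This preserves $m\le\mathrm{occ}$ because $\mathrm{occ}$ satisfies (1). Apply Lemma 2. If some high layer $C$ violates both alternatives, put
$$v=A[0,g),\qquad w=A[0,g+p_A),$$
increase $m(v)$ by one, and start a new round. Here $g>0$ because $C$ is high. We must show that $m(v)<\mathrm{occ}(v)$ held before the increase.

A *pattern* is a word placed on $[a-1,b+1)$, with $a\le0$ and $b\ge|v|$, that agrees with $A$ on $[a,b)$ and disagrees at both ends. It is *short* if $b<|w|$, and *long* otherwise. We apply $m$ and $\mathrm{occ}$ to its underlying word.

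Take a covered occurrence of $v$ that does not extend rightward to a covered occurrence of $w$, and shift it to $[0,g)$. The shifted word is not $A$, since alternative 1 fails. By (P1), the maximal interval $J\supseteq[0,g)$ on which it agrees with $A$ is finite. If $J^+$ were uncovered, Lemma 1 would give alternative 2. So $J^+$ is covered and carries a short pattern. Thus
$$m(v)\le m(w)+\sum_{\pi\text{ short}}m(\pi).$$

An occurrence of $w$ determines at most one pattern, and the occurrence at position 0 in $C$ determines none. In padded $T$, every occurrence determines one. Therefore
$$\sum_{\pi\text{ long}}m(\pi)<m(w)\le\mathrm{occ}(w)=\sum_{\pi\text{ long}}\mathrm{occ}(\pi).$$
So some long pattern has $m(\pi)<\mathrm{occ}(\pi)$. Shifting it left by a suitable multiple of $p_A$ makes it a short pattern. Hence
$$m(v)<\mathrm{occ}(w)+\sum_{\pi\text{ short}}\mathrm{occ}(\pi)=\mathrm{occ}(v).$$

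The invariant gives $W=\sum_c m(c)\le|T|\le N$ and $\sum_s m(s)\le N^2$. So there are at most $N^2$ rounds. In each round there are at most $2N$ windows modulo periods, each of length at most $N$, and both alternatives can be tested in polynomial time. ∎

Fix this family. Every input is covered by some top layer. It is a window there, because no proper extension of an input is a factor of an input. Assign each input to one such top layer. A layer is *essential* if it has assigned inputs, and *auxiliary* otherwise. Each text has at most one essential layer.

## 4. Links, requests and excess

For every text $A$ of the family that has a contact, fix one with largest right end. Denote its layer by $D_A$ and its window by $u_A=[l_A,r_A)$. We have $l_A>-p_A$, since otherwise we could shift the contact right by $p_A$. Put
$$u'_A=[\min(l_A+p_A,r_A),\,r_A)\subseteq[0,r_A).$$

A high layer $C$ on $A$ is *near* if $A$ has a contact and $f_C(0)\le r_A+p_A$. Its *target* is then $D_A$. A near layer is *deep* if it does not cover $u'_A$.

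A high layer that is not near satisfies alternative 1 of Proposition 3. Choose such a $C'$ as its target. This target is auxiliary, because it is not a top layer. It is also not deep: if $A$ has a contact, then $f_{C'}(0)>r_A$.

**Lemma 4.** *Every high layer $C$ that is not deep is joined to its target by a closed walk of cost $p_C$, called its lap. If $C$ is a near layer on $A$, the lap visits $A[0,r_A)$.*

*Proof.* Let $A$ be the text of $C$ and put $p=p_A$. If $C$ is not near, follow
$$[0,f_{C'}(0))\preceq[0,f_C(0))\preceq[p,f_{C'}(0)+p).$$
If $C$ is near, Lemma 1 gives a window $I$ of $C$ with $u'_A\subseteq I\subseteq[0,r_A+p)$. Follow
$$u_A\preceq[0,r_A)\preceq I\preceq u_A+p.$$
Both walks are read in $A$, so they are closed. ∎

**Lemma 5.** *A deep layer $C$ on $A$ is auxiliary, its target has strictly larger period, and $|u'_A|>p_A$.*

*Proof.* The high layer $C$ does not cover $u'_A$, so $|u'_A|>p_A$. Thus $u'_A=[l_A+p_A,r_A)$ and $|u_A|>2p_A$. By (P1), $p_{D_A}>p_A$.

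Every window of $C$ has a translate $[a,b)$ with $l_A<a\le l_A+p_A$. Then $b\le f_C(l_A+p_A)<r_A$. So its word is a proper factor of $A[u_A]$, which is a factor of an input. Hence no window of $C$ is an input. ∎

Classify the layers in order of increasing period, which Lemma 5 permits:

- A layer is a *hub* if it is the target of a requester.
- A deep layer that is not a hub is a *requester*.
- A high layer that is neither deep nor a hub is *linked*. It has a *near link* if it is near, and a *down link* otherwise.

All remaining layers are low. The *parent* of a requester or a linked layer is its target. Other layers have no parent.

We use the following observation twice. Let $D$ have period $q$, and let $A_1,\dots,A_t$ be distinct texts, of periods $p_1,\dots,p_t$, with $D_{A_i}=D$. Write their contact windows as $u_i=[l_i,r_i)$ in the coordinates of $D$. After translating by multiples of $q$ and renumbering,
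$$u_1\preceq\dots\preceq u_t\preceq u_{t+1}:=u_1+q.$$
Put $p_{t+1}=p_1$. The overlap of two consecutive windows is a factor of both their texts, so (P1) gives
$$|u_1|<q+p_1,\qquad r_i-l_{i+1}<p_i+p_{i+1}\quad(1\le i\le t,\ \text{if }t\ge2).\tag{2}$$

**Lemma 6.** *A hub $D$ and all its requesters meet a single closed walk through $\varepsilon$ whose cost is at most the sum of their periods.*

*Proof.* Apply (2) to the texts of the requesters, and put $u'_i=[l_i+p_i,r_i)$. Spell $u_1$ from $\varepsilon$ and delete down to $u'_1$.

For $i<t$, proceed from $u'_i$ by deleting until the left end is $l_{i+1}+p_{i+1}$ or the word is empty. By (2) and Lemma 5, this takes the length from above $p_i$ to below $p_i$. Then append letters to reach $u'_{i+1}$, at cost at most $r_{i+1}-r_i$. From $u'_t$, delete down to $\varepsilon$.

A requester on $A_i$ covers all intervals shorter than $p_i$ and does not cover $u'_{A_i}$. By Lemma 1, the deletions from $u'_i$ meet it. The walk meets $D$ at $u_1$. Its cost is at most $r_t-l_1$, which by (2) is less than $q+p_1$ if $t=1$, and less than $q+p_t+p_1$ otherwise. ∎

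The *excess* $e(A)$ of a text is the maximum of $h(C)-p_A$ over its near layers, or 0 if it has none. Write $z_+=\max(z,0)$.

**Lemma 7.**

(a) $\sum_A e(A)\le\mathrm{OPT}$.

(b) *For every layer $D$, we have* $\sum_{A:\,D_A=D}(e(A)-2p_A)_+\le p_D$.

*Proof.* (a) Let $n_\ell$ be the number of distinct factors of $T$ of length $\ell$. For $1\le\ell<|T|$, form a directed graph on these factors, with one arc from prefix to suffix for each factor of length $\ell+1$. It is weakly connected, so its space of circulations has dimension $n_{\ell+1}-n_\ell+1$.

Suppose $p_A\le\ell<p_A+e(A)$. All factors of $A$ of length $\ell+1$ are covered, so they occur in $T$. They form a closed walk in this graph whose lexicographically largest arc is $A[0,\ell+1)$. By (P2), these largest arcs differ for different such texts. The corresponding circulations are therefore linearly independent. Summing over $\ell$,
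$$\sum_A e(A)\le\sum_{\ell=1}^{|T|-1}(n_{\ell+1}-n_\ell+1)\le|T|.$$

(b) A near layer has $h(C)\le f_C(0)\le r_A+p_A$, so $e(A)\le|u_A|$. Apply (2) to the texts whose terms are positive. It gives $\sum_i|u_i|\le p_D+2\sum_i p_i$. ∎

## 5. Connecting a partial family

Let $Z$ be a set of words. Give each layer a status: *active*, *anchored* or *removed*. The statuses are *admissible* if:

- **(A1)** Every anchored layer is essential, and one of its inputs occurs in a word of $Z$. Every input of a removed layer occurs in a word of $Z$.
- **(A2)** Every requester of an active hub is active.
- **(A3)** The parent of an active layer with a down link is not removed.

An active layer is *stranded* if it has a near link to a removed parent, or if it is a requester whose parent is not active. A text is stranded if one of its layers is.

**Proposition 8.** *From admissible statuses one can construct, in polynomial time, a common superstring of length at most*
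$$\Phi=\sum_{z\in Z}|z|+\sum_{C\text{ anchored}}p_C+2\sum_{C\text{ active}}p_C+\sum_{A\text{ stranded}}e(A).$$

*Proof.* The input occurrences in a word $z$ form a chain under $\preceq$, since none contains another. So a closed walk through $\varepsilon$ of cost $|z|$ visits them all. Take these walks for $z\in Z$, together with all layers that are not removed. The anchored layers and the inputs of removed layers are now rooted.

Each active layer $C$ has a remaining budget $p_C$. Spend it as follows.

- Root each active hub and its requesters by Lemma 6.
- Root every other active low layer by an excursion to a shortest window.
- For a stranded text $A$, take the excursion to a shortest window of its highest near layer. By nestedness and Lemma 1, it meets every near layer on $A$, and hence every stranded one. It costs $p_A+e(A)$, of which one stranded layer pays $p_A$.
- Give every remaining active layer its lap. Such a layer is linked, and its parent is not removed.

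Following parents from a layer of the last kind, we either reach a rooted layer or enter a cycle of layers of that kind. It remains to root each such cycle.

Down links decrease $f(0)$, so the cycle contains a near link. A near link in the cycle joins different texts: otherwise (P1) would give $|u_A|<p_A$, making its target low. So the cycle contains a near link from a layer $C$ on $A$ to a layer $D$ on a smaller text. By (P2), $r_A<p_D$.

Replace the lap of $D$ by the excursion to $A[0,r_A)$. This stays within the budget of $D$. By Lemma 4 it roots the lap of $C$, and hence $D$. The other layers of the cycle are still joined to $D$ by laps. ∎

With $Z=\varnothing$ and every layer active, $\Phi=2W$. This recovers the factor 2 of [8].

## 6. The fragment program

Put $k=200001$ and $\kappa=1+2/(k-1)=1.00001$. A *fragment* is a word whose positions can be covered by at most $k$ occurrences of inputs. All fragments can be listed in time $N^{O(k)}$.

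A fragment *touches* an essential layer $E$ if it contains at least one input of $E$. It *contains* $E$ if it contains all of them. Consider the linear program
$$\text{minimize }\sum_z|z|\,\xi_z\quad\text{subject to}\quad \xi\ge0,\quad \sum_{z\text{ touches }E}\xi_z+\sum_{z\text{ contains }E}\xi_z\ge2\quad\text{for all essential }E .$$

**Lemma 9.** *Its optimum is at most $\kappa\cdot\mathrm{OPT}$.*

*Proof.* By optimality, every position of $T$ lies in an input occurrence. Take a minimal cover of $T$ by such occurrences $I_1,\dots,I_n$, ordered from left to right. Each position lies in at most two of them, so $\sum_i|I_i|\le2|T|$. Since no input occurrence contains another, every input occurrence lies in some $I_i\cup I_{i+1}$ or equals $I_n$.

Cut this sequence at the indices in one residue class modulo $k-1$, putting each cut interval in both adjacent blocks. Each block spans a fragment, and every input occurs in one of these fragments. Their total length is at most $|T|$ plus the lengths of the cut intervals. For the best residue class this is at most $\kappa|T|$.

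Each essential layer is contained in one of these fragments or touched by at least two. Their multiplicities therefore form a feasible solution. ∎

Compute an optimal rational solution $\xi$, and put
$$a_E=\min\Bigl(1,\sum_{z\text{ contains }E}\xi_z\Bigr).$$
The fragments touching $E$ have total $\xi$-mass at least $2-a_E$.

Choose rationals $0<x<1$ and $\lambda\ge-\ln(1-x)$, and write
$$y=1-x,\qquad \hat x=1-y^2=2x-x^2=x+xy.$$
Put each fragment $z$ into $Z$ independently with probability $\min(1,\lambda\xi_z)$. The expected total length of $Z$ is at most $\lambda\kappa\,\mathrm{OPT}$.

**Lemma 10.** *Using additional independent bits, one can define increasing events $X_E\subseteq H_E$ with*
$$\Pr X_E=a_Ex,\qquad \Pr H_E=a_Ex+(1-a_E)\hat x .$$
*On $X_E$ some word of $Z$ contains $E$, and on $H_E$ some word of $Z$ touches $E$.*

*Proof.* A set of fragments of mass $\mu$ misses $Z$ with probability at most $y^\mu$. Put $a=a_E$. By convexity, $E$ is contained with probability at least $1-y^a\ge ax$. It is touched with probability at least $1-y^{2-a}\ge ax+(1-a)\hat x$.

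Let $X_E$ be the event that $E$ is contained and a new bit is 1. Let $H_E$ be the union of $X_E$ with the event that $E$ is touched and a second new bit is 1. Choose the two rational biases, in this order, to give the stated probabilities. ∎

We also introduce a dummy symbol $*$, with $a_*=0$, $X_*=\varnothing$, and $H_*$ given by one more independent bit with probability $\hat x$.

## 7. Three policies

The *stack* of an essential layer $E$ consists of $E$ and the layers reached from it by following down links. Different stacks are disjoint, and no stack contains a requester.

To define the *sponsor* $\sigma(C)$, follow parents from $C$ until the first layer that lies in a stack, possibly $C$ itself. The sponsor is the essential layer of that stack. If no stack is reached, it is $*$. A layer has the same sponsor as its parent whenever it has a down link or lies in no stack.

The three policies assign statuses as follows.

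- **Eager.** An essential layer $E$ is removed on $X_E$ and anchored on $H_E\setminus X_E$. An auxiliary layer $C$ is removed on $H_{\sigma(C)}$.
- **Lazy.** Essential layers are treated as in Eager. An auxiliary layer $C$ is removed on $X_{\sigma(C)}$.
- **Cautious.** Nothing is removed. Let $\rho_E$ be the sum of $e(A)$ over the texts of the requesters of $E$. An essential layer $E$ is anchored on $H_E$, provided that $\rho_E\le p_E$.

In all other cases a layer is active.

Cautious is clearly admissible. For the other two policies, (A1) follows from Lemma 10. For (A2) and (A3), observe that if a layer is active, so is every auxiliary layer with the same sponsor. This applies to a hub and its requesters, and to a layer and the target of its down link.

### The quantities in the analysis

Call a text $A$ *dependent* if it has an essential layer $E_A$ whose stack contains a layer with a near link. Then $E_A$ is linked, so it is not a hub.

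For a text with a contact, put $b_A=a_{\sigma(D_A)}$. Put $c_A=1-b_A$ if $D_A$ is auxiliary, and $c_A=0$ if $D_A$ is essential.

From now on, measure lengths in units of OPT, so that $W\le1$. Define three sums of periods,
$$G=\sum_{C}a_{\sigma(C)}\,p_C,\qquad F=\sum_{C\text{ auxiliary}}(1-a_{\sigma(C)})\,p_C,\qquad L=\sum_{E\text{ essential, not a hub}}a_E\,p_E,$$
and four sums of excesses,
$$V_1=\sum_{A\text{ dependent}}b_A\,e(A),\qquad V_2=\sum_{A\text{ dependent}}c_A\,e(A),$$
$$Y=\sum_{A\text{ dependent}}(1-a_{E_A})(b_A+c_A)\,e(A),\qquad R=\sum_{E\text{ essential}}(1-a_E)\,\rho_E .$$
All seven are nonnegative and independent of $x$. Note that $\sum_{E\text{ essential}}(1-a_E)p_E=W-G-F$.

**Lemma 11.**
$$V_1+V_2+R\le1,\tag{3}$$
$$V_1+V_2-Y\le G+F+2L.\tag{4}$$

*Proof.* In $V_1+V_2+R$, the coefficient of $e(A)$ is at most $b_A+(1-b_A)=1$. Indeed, a text contributes to $V_2$ only when $D_A$ is auxiliary, and to $R$ only when $D_A$ is essential. So (3) follows from Lemma 7(a).

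For (4), summing over dependent texts,
$$V_1+V_2-Y=\sum a_{E_A}(b_A+c_A)\,e(A)\le\sum(b_A+c_A)(e(A)-2p_A)_++2\sum a_{E_A}p_A .$$
The last term is at most $2L$. Group the preceding sum by $D=D_A$. The factor $b_A+c_A$ equals $a_D$ for essential $D$, and 1 for auxiliary $D$. By Lemma 7(b), that sum is at most
$$\sum_{D\text{ essential}}a_Dp_D+\sum_{D\text{ auxiliary}}p_D=G+F.\qquad∎$$

**Lemma 12.** *Put $K=2+\lambda\kappa-\hat x$. Then*
$$\mathbb E\,\Phi_{\rm Eager}\le K-x^2G-\hat xF+xyV_1+\hat xyV_2-x^2yY,\tag{5}$$
$$\mathbb E\,\Phi_{\rm Lazy}\le K+xV_1+\hat x(F+R),\tag{6}$$
$$\mathbb E\,\Phi_{\rm Cautious}\le K+\hat x(G+F+R)-xL.\tag{7}$$

*Proof.* In each policy the fragments contribute at most $\lambda\kappa$.

*Stranded layers under Eager and Lazy.* Let $C$ be a stranded layer on $A$. Its parent is $D=D_A$, which is not active.

Suppose $C$ lies in no stack. Then $C$ is auxiliary and $\sigma(C)=\sigma(D)$. If $D$ were auxiliary, it would be active like $C$. So $D$ is essential. Under Eager, the activity of $C$ means that $H_D$ fails, again making $D$ active. Under Lazy it means that $X_D$ fails, so $D$ is anchored and $C$ is a requester.

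Suppose instead that $C$ lies in a stack. Then $C$ is not a requester, so $A$ is dependent and $D$ is removed. Under Eager, the activity of $C$ also means that $H_{E_A}$ fails.

*Eager.* An essential layer $E$ has expected cost
$$p_E(2-\Pr H_E-\Pr X_E)=p_E\bigl(2-2a_Ex-(1-a_E)\hat x\bigr).$$
An auxiliary layer $C$, with $a=a_{\sigma(C)}$, has expected cost $p_C(2-2ax-2(1-a)\hat x)$. These costs sum to
$$(2-\hat x)W-x^2G-\hat xF .$$

Only a dependent text $A$ can be stranded, and only if $D_A$ is removed while $H_{E_A}$ fails. The first event is increasing and has probability $b_Ax+c_A\hat x$. The second is decreasing and has probability $y-(1-a_{E_A})xy$.

Harris's inequality [15] states that, for independent bits, an increasing and a decreasing event occur together with probability at most the product of their probabilities. Since $\hat x\ge x$, this product is at most
$$y(b_Ax+c_A\hat x)-x^2y(1-a_{E_A})(b_A+c_A).$$
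Multiply by $e(A)$, sum, and use $W\le1$. This gives (5).

*Lazy.* An auxiliary layer now has expected cost $p_C(2-2a_{\sigma(C)}x)$. The layers therefore cost $(2-\hat x)W-x^2G+\hat xF$ in total.

For a dependent text, $D_A$ is removed with probability $b_Ax$. An essential hub $D$ is anchored with probability $(1-a_D)\hat x$. So stranded texts contribute at most $xV_1+\hat xR$, and (6) follows.

*Cautious.* Relative to the cost $2W$, anchoring $E$ saves $p_E$ and strands exactly the texts of its requesters. The expected net saving at $E$ is
$$\bigl(a_Ex+(1-a_E)\hat x\bigr)(p_E-\rho_E)_+ .$$
Since $\rho_E=0$ unless $E$ is a hub, these savings total at least $xL+\hat x(W-G-F-R)$. This gives (7). ∎

## 8. The algorithm and its guarantee

Construct the layers and solve the fragment program. Run the following four experiments, derandomized as described below, and return the shortest superstring. In each row $\lambda\ge-\ln(1-x)$.

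| Policy | $x$ | $\lambda$ |
|---|---|---|
| Lazy | 0.0008 | 0.00080033 |
| Cautious | 0.0008 | 0.00080033 |
| Eager | 0.05 | 0.0513 |
| Eager | 0.3 | 0.357 |

**Derandomization.** The status of a layer depends only on the events $X$ and $H$ of its sponsor. Whether a text $A$ is stranded depends only on the events of $\sigma(D_A)$ and of the essential layer on $A$, if there is one.

So $\Phi$ is a sum of polynomially many terms, each a function of a bounded number of disjunctions of independent bits. By inclusion–exclusion, its conditional expectations can be computed exactly in polynomial time. Fix the bits one at a time without increasing the conditional expectation, and apply Proposition 8. The resulting superstring has length at most $\mathbb E\,\Phi$. The total running time is $N^{O(k)}$, which is polynomial.

**Proof of Theorem 1.** Suppose that Lazy and Cautious both have $\mathbb E\,\Phi>2-10^{-6}$. For their parameters,
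$$\frac{\hat x-\lambda\kappa-10^{-6}}{x}>\frac{0.00159936-0.00080034-0.000001}{0.0008}>0.9975 .$$
Since $\hat x\le2x$, inequalities (6) and (7) give
$$V_1+2(F+R)>0.9975,\qquad 2(G+F+R)-L>0.9975 .\tag{8}$$

Put $\Delta=1-V_1-V_2-R$, which is nonnegative by (3), and put $\Gamma=G+F+R+\Delta+Y$. Inequality (4) says that $1\le\Gamma+2L$. By (8), $2L<4\Gamma-1.995$. Hence
$$\Gamma>0.599.\tag{9}$$

Now substitute $V_2=1-V_1-R-\Delta$ into (5):
$$\mathbb E\,\Phi_{\rm Eager}-2\le\lambda\kappa-x\hat x-xy^2V_1-x^2G-\hat xF-\hat xy(R+\Delta)-x^2yY .$$
Since $\hat x\ge\hat xy=2xy^2+x^2y$, it follows that
$$\mathbb E\,\Phi_{\rm Eager}-2\le\lambda\kappa-x\hat x-xy^2\bigl(V_1+2(F+R)\bigr)-x^2y\,\Gamma .$$
Take $x=0.05$ and $\lambda=0.0513$. By (8) and (9), the right side is less than
$$0.051300513-0.004875-0.045125\cdot0.9975-0.002375\cdot0.599<-9\cdot10^{-6}.$$
So at least one of the first three experiments has $\mathbb E\,\Phi\le2-10^{-6}$. ∎

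**Proof of Theorem 2.** Let $A$ be dependent and let $s$ be an input of $E_A$. Since $s$ is a window of the top layer, $0<e(A)\le|s|-p_A$. The string $s$ has period $p_A$, so it has a border of length $|s|-p_A$. Thus $|s|-p_A\le\beta|s|$, which gives $e(A)\le p_A\,\beta/(1-\beta)$.

Summing over dependent texts gives $V_1+V_2\le\beta/(1-\beta)$. In the fourth experiment, $\hat x=0.51$ and $xy\le\hat xy=0.357$. By (5),
$$\mathbb E\,\Phi_{\rm Eager}\le2+0.357\kappa-0.51+0.357(V_1+V_2)\le1.848+\frac{0.357\,\beta}{1-\beta}.\qquad∎$$

## References

1. M. Cairo, R. Rizzi, A. I. Tomescu, E. C. Zirondelli. Genome assembly, from practice to theory: safe, complete and linear-time. arXiv:2002.10498, 2020.
2. J. Tarhio, E. Ukkonen. A greedy approximation algorithm for constructing shortest common superstrings. *Theoret. Comput. Sci.* 57, 1988.
3. A. Blum, T. Jiang, M. Li, J. Tromp, M. Yannakakis. Linear approximation of shortest superstrings. *J. ACM* 41, 1994.
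4. Z. Sweedyk. A 2½-approximation algorithm for shortest superstring. *SIAM J. Comput.* 29, 1999.
5. M. Mucha. Lyndon words and short superstrings. SODA 2013.
6. M. Englert, N. Matsakis, P. Veselý. Approximation guarantees for shortest superstrings: simpler and better. ISAAC 2023.
7. N. Chukhin, A. S. Kulikov, I. Mihajlin, A. Smal. A tight cycle-cover inequality for shortest common superstring. arXiv:2609.27921, 2026.
8. OpenAI. A polynomial-time 2-approximation for shortest common superstring. Preprint, github.com/openai/math, 24 September 2026.
9. N. Chukhin, R. Gajjala, J. Harviainen, A. S. Kulikov, I. Mihajlin, H. Shibata, A. V. Smal. The greedy superstring conjecture is false. arXiv:2609.01365, 2026.
10. A. Golovnev, A. S. Kulikov, A. Logunov, I. Mihajlin, M. Nikolaev. Collapsing superstring conjecture. arXiv:1809.08669, 2018.
11. S. Brlek, S. Li. On the number of squares in a finite word. arXiv:2204.10204, 2022.
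12. N. Bansal, A. Caprara, M. Sviridenko. A new approximation method for set covering problems, with applications to multidimensional bin packing. *SIAM J. Comput.* 39, 2009.
13. J. Byrka, F. Grandoni, T. Rothvoß, L. Sanità. Steiner tree approximation via iterative randomized rounding. *J. ACM* 60, 2013.
14. N. J. Fine, H. S. Wilf. Uniqueness theorems for periodic functions. *Proc. Amer. Math. Soc.* 16, 1965.
15. T. E. Harris. A lower bound for the critical probability in a certain percolation process. *Proc. Cambridge Philos. Soc.* 56, 1960.
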